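\documentclass[a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Oi}{\mathcal O_\infty}
\newcommand{\Ot}{\mathcal O_2}
\newcommand{\Qi}{\mathbb Q(i)}
\newcommand{\Prim}{\operatorname{Prim}}

\begin{document}

\title[Direct summands of group $C^*$-algebras]
{$\Oi$-stable $C^*$-algebras as direct summands\\ of group $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

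\keywords{Full group $C^*$-algebras, groupoid models, direct summands,
property (T), Cuntz algebras, Thompson's group}
\subjclass[2020]{Primary 46L05, 22D25; Secondary 22A22, 22D55, 46L80}

\begin{abstract}
We prove that every separable unital $\Oi$-stable $C^*$-algebra is
isomorphic to a direct summand of the full $C^*$-algebra of a finitely
generated torsion-free group with property (T). Up to a complementary
summand, every such algebra therefore has an untwisted \'etale groupoid
model with a single unit. Nuclearity, exactness, simplicity and the
universal coefficient theorem play no role in the hypotheses.

It follows that every separable $C^*$-algebra is $KK$-equivalent to a
direct summand of a group $C^*$-algebra. Among unital simple separable
nuclear $\mathcal Z$-stable algebras, the direct summands of
$C^*$-algebras of Kazhdan groups are exactly the Kirchberg algebras.

The proof has two main parts. We construct Kazhdan groups of unitaries
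that generate a prescribed algebra. We then show that the
representations of these groups which preserve linear relations are cut
out by a central projection of the full group $C^*$-algebra.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:introduction}

We study the realization of $C^*$-algebras by groupoids when a
complementary direct summand is allowed. A \emph{direct summand} of a
unital $C^*$-algebra $E$ is an algebra $zE$ with $z$ a central
projection. Equivalently, it is the ideal corresponding to a closed and
open subset of $\Prim E$.

The question of which $C^*$-algebras come from groupoids goes back to
Renault's construction \cite{Renault1980}. The general positive answers
come from classification theory. Li \cite{Li2020} found Cartan
subalgebras in all classifiable simple $C^*$-algebras, and Evington and
Sibbel \cite{EvingtonSibbel2026} showed that they all have
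$C^*$-diagonals. A separable nuclear algebra with a Cartan subalgebra
satisfies the universal coefficient theorem (UCT) \cite{BarlakLi2017}.
Thus even for Kirchberg algebras, a Cartan model for all of them would
solve the UCT problem.

On the negative side, untwisted groupoid algebras are isomorphic to
their opposites \cite{BussSims2021}. Buss, Garcia and Pacheco proved
that $B(H)$, for infinite-dimensional $H$, has no reduced twisted
Hausdorff \'etale model, and asked whether all separable algebras have
one \cite{BGP2026a}. They went on to show that the von Neumann algebras
with such a model are the subhomogeneous ones \cite{BGP2026b}. Their
obstructions are detected in the regular representations, and they
point out that these say nothing about algebras contained in the kernel
of the regular quotient \cite[Section~3.2]{BGP2026b}. We show that, for
separable algebras, this kernel can split off an essentially arbitrary
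purely infinite piece, already when the groupoid is a group.

Recall that $A$ is \emph{$\Oi$-stable} if $A\cong A\otimes\Oi$.

\begin{theorem}[Main theorem]
\label{thm:main}
Let $A$ be a separable unital $\Oi$-stable $C^*$-algebra. There are a
finitely generated torsion-free group $\Gamma$ with property
\textup{(T)} and a $C^*$-algebra $A'$ such that
\[
        C^*(\Gamma)\cong A\oplus A'.
\]
\end{theorem}

The theorem applies to the Cuntz algebras, to all unital Kirchberg
algebras whether or not they satisfy the UCT, and to $A_0\otimes\Oi$ and
$A_0\otimes\Ot$ for every separable unital $A_0$. Since $A$ has no
tracial state and $C_r^*(\Gamma)$ has a faithful one, the summand $A$
lies in the kernel of the regular quotient. In particular $A'\neq0$.

\begin{corollary}[Consequences]
\label{cor:main}
The following statements hold.
\begin{enumerate}
\item A unital simple separable nuclear $\mathcal Z$-stable
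      $C^*$-algebra is isomorphic to a direct summand of the full
      $C^*$-algebra of a Kazhdan group if and only if it is purely
      infinite.
\item Every separable $C^*$-algebra is $KK$-equivalent to a direct
      summand of the full $C^*$-algebra of a Kazhdan group. In
      particular, every $\mathbb Z/2$-graded countable abelian group is
      a direct summand of $K_*(C^*(\Gamma))$ for some Kazhdan group
      $\Gamma$.
\item For every separable unital $C^*$-algebra $A$ there is a Kazhdan
      group $\Gamma$ such that $\Prim A$ is homeomorphic to a closed
      and open subset of $\Prim C^*(\Gamma)$.
\end{enumerate}
\end{corollary}

The hypothesis of $\Oi$-stability cannot simply be dropped. Part (1)
shows this for Kazhdan groups, and $C[0,1]$ is not a direct summand of
the $C^*$-algebra of any discrete group (Remark~\ref{rem:interval}).

The classical direct summands of $C^*(\Gamma)$ come from two sources.
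A finite-dimensional irreducible representation of a Kazhdan group gives
a matrix summand \cite{Wang1975,AkemannWalter1981,Valette1984}. A normal
Kazhdan subgroup $N$ gives the summand $C^*(\Gamma/N)$, and twisted
versions of it. All these summands have tracial states. More recently,
Kazhdan projections have been used to produce proper isometries
\cite{Moradi2026}, and a full group $C^*$-algebra provided a
counterexample to Kirchberg's embedding problem \cite{OpenAI2026}. We
know of no earlier example in which a Cuntz algebra is a direct summand
of a group $C^*$-algebra. Our result does not address the reduced
embedding problem, where Nishikawa \cite{Nishikawa2026} has shown that
every separable quasidiagonal algebra embeds into a reduced \'etale
groupoid algebra.

The groups we use consist of unitaries of the algebra to be realized.
They contain Thompson's group $V$, acting on a Cantor set $X$ through a
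copy of $\Ot$, and they have a subgroup $G_W$ for each nonempty clopen
set $W\subseteq X$. Section~\ref{sec:independence} proves the basic
tool: in every unitary representation, the projections onto the fixed
vectors of $G_W$ and $G_{W'}$ commute whenever $W$ meets $W'$. The
argument is in the tradition of the Mautner phenomenon and of de
Finetti's theorem.

Section~\ref{sec:kazhdan} uses this to construct Kazhdan groups that
contain prescribed unitaries. The group acts on two tensor factors, and
each factor controls unitaries of the other, as in Brin's group $2V$
\cite{Brin2004}. Property (T) is imported from
$\mathrm{SL}_3(\mathbb Z)$ through Kirchberg's embedding theorem.

Section~\ref{sec:linear} constructs the central projection. We compress
a $2\times2$ Hadamard matrix to the fixed vectors of a subgroup $G_W$.
The idea that such a compression counts particles comes from Olshanski's
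semigroup method \cite{Olshanski1990}. Here property (T) places the
compression in $C^*(G)$, and an inclusion--exclusion inequality isolates
its one-particle eigenvalue. On the resulting summand all
$\Qi$-linear relations among the elements of $G$ hold.

Section~\ref{sec:norm} arranges that these relations determine the
norm. It packs a sequence of elements into a single one, as in the
single-generation theorem of Olsen and Zame \cite{OlsenZame1976}.
Section~\ref{sec:unit} removes a restriction on the $K_0$-class of the
unit, and Section~\ref{sec:proof} completes the proofs.

\section{Standard inputs and notation}
\label{sec:inputs}

\subsection{Kazhdan groups}

All groups are discrete and countable. We omit the name of a unitary
representation from formulas. A sequence of unit vectors is
\emph{almost invariant} if $\|g\xi_n-\xi_n\|\to0$ for every $g$. A group
is \emph{Kazhdan}, or has property (T), if every representation with an
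almost invariant sequence has a nonzero fixed vector. The distance from
$\xi_n$ to the fixed vectors then tends to zero. Kazhdan groups are
finitely generated, they are closed under quotients and extensions, and
$\mathrm{SL}_3(\mathbb Z)$ is one of them \cite{BHV2008}.

If $K\leq\Gamma$, then $C^*(K)\subseteq C^*(\Gamma)$. If $K$ is Kazhdan,
then $C^*(K)$ contains a projection which acts, in every representation,
as the projection onto the $K$-fixed vectors \cite{AkemannWalter1981}.
This is the \emph{Kazhdan projection} of $K$.

A contractive idempotent on a Hilbert space is an orthogonal projection.
We use this in the following form.

\begin{lemma}[Idempotent compressions]
\label{lem:idempotent}
Let $p$ be a projection and $u$ a unitary such that $pup$ is idempotent.
Then $pup$ is the projection onto the vectors fixed by both $p$ and $u$.
Moreover $\|\xi-pup\xi\|\leq\|\xi-u\xi\|$ whenever $p\xi=\xi$.
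\end{lemma}

\begin{proof}
If $pup\xi=\xi$, then $p\xi=\xi$ and $\|pu\xi\|=\|u\xi\|$, so $u\xi=\xi$.
The converse is clear. Finally $\xi-pup\xi=p(\xi-u\xi)$ when $p\xi=\xi$.
\end{proof}

\subsection{Regions, charts and Thompson's group}

Let $s_0,s_1$ be the generators of $\Ot$ and let
$X=\{0,1\}^{\mathbb N}$. A finite word $\mu$ determines an isometry
$s_\mu$ and a cylinder $[\mu]\subseteq X$. A clopen set $W$ determines a
projection $e_W\in\Ot$, with $e_{[\mu]}=s_\mu s_\mu^*$. A \emph{region}
is a nonempty clopen set, and it is \emph{proper} if it is not $X$.

A \emph{chart onto $W$} is an isometry $t=\sum_k s_{\mu_k}s_{\nu_k}^*$,
where the $[\nu_k]$ partition $X$ and the $[\mu_k]$ partition $W$. It
induces a homeomorphism $X\to W$. Every region has a chart. The charts
onto $X$ form Thompson's group $V$, and two charts onto the same region
differ by right multiplication by an element of $V$. The group $V$ is
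finitely generated \cite{CFP1996}, and it is generated by transpositions
of disjoint cylinders \cite{Brin2004}.

Call a tuple of charts $(t_1,\ldots,t_m)$ \emph{admissible} if the
corresponding regions are disjoint and their union is proper. Adding a
chart onto the complement gives the first of the following facts, and
the second is a special case.
\begin{enumerate}
\item[(V1)] The group $V$ acts transitively on admissible $m$-tuples by
left multiplication. In particular it acts transitively on proper
regions.
\item[(V2)] If $t$ is a chart and $U$ is a proper region, then
$te_U=ve_U$ for some $v\in V$.
\end{enumerate}
For an admissible tuple and a scalar unitary matrix $u=(u_{kl})$, put
\[
   u[t_1,\ldots,t_m]=\sum_{k,l}u_{kl}t_kt_l^*+1-\sum_kt_kt_k^*.
\]
We shall use
\[
   H=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}
   \qquad\text{and}\qquad
   \iota_U=ie_U+1-e_U .
\]
By (V1), all the unitaries $H[t,t']$ are conjugate under $V$. So are all
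the $\iota_U$ with $U$ a proper region.

\subsection{Saturated groups}

Let $B$ be a unital $C^*$-algebra with a fixed unital copy of $\Ot$.
A unitary $g\in B$ is \emph{supported in} $W$ if $g-1=e_W(g-1)e_W$. It
is \emph{localized} if it is supported in a proper region. Unitaries
supported in disjoint regions commute. For a chart $t$ onto $W$, put
\[
        g^t=tgt^*+1-e_W .
\]
The map $g\mapsto g^t$ is an injective homomorphism, and
\begin{equation}
\label{eq:transport}
   g^t=vgv^{-1}
   \quad\text{if $g$ is supported in $U$ and $te_U=ve_U$.}
\end{equation}

\begin{definition}[Saturated group]
A subgroup $G\leq U(B)$ is \emph{saturated} if it contains $V$ and is
generated by localized elements. For a region $W$, put
$G_W=\{g^t:g\in G\}$, where $t$ is any chart onto $W$.
\end{definition}

The group $G_W$ does not depend on $t$, because $V\subseteq G$. The
group $V$ is saturated, and $V_W$ consists of all its elements that are
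supported in $W$.

\begin{lemma}[Local subgroups]
\label{lem:local}
Let $G$ be saturated, and let $W,W'$ be regions.
\begin{enumerate}
\item $G_W\subseteq G$, and $vG_Wv^{-1}=G_{vW}$ for $v\in V$. If
      $W\subseteq W'$, then $G_W\subseteq G_{W'}$.
\item If $g\in G$ is supported in a region $U\subsetneq W$, then
      $g\in G_W$.
\item If $W\cap W'\neq\varnothing$, then $G_W$ and $G_{W'}$ generate
      $G_{W\cup W'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (V2) and \eqref{eq:transport}, $g^t\in G$ for every localized
$g\in G$, and hence for every $g\in G$. The conjugation formula is
immediate. If $t,t'$ are charts onto $W\subseteq W'$, then $t''=t'^*t$
is a chart and $g^t=(g^{t''})^{t'}$.

(2) Let $t$ be a chart onto $W$. The region $U'=t^{-1}(U)$ is proper, so
$te_{U'}=ve_{U'}$ for some $v\in V$. By \eqref{eq:transport},
$g=(v^{-1}gv)^t$.

(3) Using a chart, assume that $W\cup W'=X$. Every transposition of
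cylinders is a product of transpositions $(a\,b)$ of arbitrarily small
cylinders. If $a$ and $b$ are small enough, each lies in $W$ or in $W'$,
and some cylinder $c\subseteq W\cap W'$ is disjoint from both. The
identity $(a\,b)=(a\,c)(b\,c)(a\,c)$ shows that $V_W$ and $V_{W'}$
generate $V$. By (V1) and (2), every localized element of $G$ is
conjugate under $V$ to an element of $G_W$.
\end{proof}

\section{Independence of fixed vectors}
\label{sec:independence}

The results of this section hold in every unitary representation.

\begin{lemma}[Shrinking]
\label{lem:shrinking}
Let $V$ act unitarily on a Hilbert space. Let $(r_U)$ be an increasing
or decreasing family of projections, indexed by the proper regions, with
$vr_Uv^{-1}=r_{vU}$. If $\xi$ is $V$-fixed, then $r_U\xi$ does not depend
on $U$.
\end{lemma}

\begin{proof}
By (V1), the norm $\|r_U\xi\|$ does not depend on $U$. If
$U\subseteq U'$, the two projections are comparable, so
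$r_U\xi=r_{U'}\xi$. Any two proper regions contain subregions whose union
is proper, so they are joined by a chain of inclusions.
\end{proof}

\begin{proposition}[Independence]
\label{prop:independence}
Let $G$ be saturated. In a unitary representation of $G$, let $p_W$ be
the projection onto the $G_W$-fixed vectors. If
$W\cap W'\neq\varnothing$, then
\[
        p_Wp_{W'}=p_{W\cup W'} .
\]
\end{proposition}

\begin{proof}
Put $W_0=W\cap W'$, and let $\xi$ be $G_{W'}$-fixed. Apply
Lemma~\ref{lem:shrinking} to $V_{W_0}\cong V$ and the projections
$p_{W\setminus Y}$, where $Y\subsetneq W_0$ is a region. It shows that
\[
        \eta=p_{W\setminus Y}\,\xi
\]
does not depend on $Y$. Choose disjoint regions $Y_1,Y_2$ with
$Y_1\cup Y_2\subsetneq W_0$. By Lemma~\ref{lem:local}(3), the groups
$G_{W\setminus Y_1}$ and $G_{W\setminus Y_2}$ generate $G_W$. Hence
$\eta$ is $G_W$-fixed, and $\eta=p_W\eta=p_W\xi$.

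The group $G_{Y\cup(W'\setminus W)}$ fixes $\xi$ and commutes with
$G_{W\setminus Y}$. Therefore it fixes $\eta$. Together with $G_W$ it
generates $G_{W\cup W'}$. Thus $p_W\xi=p_{W\cup W'}\xi$, as required.
\end{proof}

For a group $L$ and a region $U$, let $C(U,L)$ be the group of locally
constant maps $X\to L$ that equal $1$ outside $U$. Write $g_U$ for the
map equal to $g$ on $U$ and to $1$ elsewhere. The group $V$ acts on
$C(X,L)$ by translation.

\begin{lemma}[Spectral gap for labels]
\label{lem:labels}
Let $L$ be generated by a finite set $S$. In a unitary representation of
$C(X,L)\rtimes V$, let $r_U$ be the projection onto the $C(U,L)$-fixed
vectors. If $\xi$ is $V$-fixed and $U$ is a proper region, then
\[
   r_X\xi=r_U\xi
   \qquad\text{and}\qquad
   \|\xi-r_X\xi\|\leq\sum_{g\in S}\|g_U\xi-\xi\| .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:shrinking}, $r_U\xi=r_{U^c}\xi$. This vector is fixed
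by $C(U,L)\times C(U^c,L)=C(X,L)$, so it equals $r_X\xi$.

Let $p_W$ be the projection onto the $V_W$-fixed vectors, and put
$p=p_X$. By (V1), the operator $Z(g)=pg_Up$ is the same for all proper
regions $U$. Let $U,U'$ be disjoint with proper union. The element $g_U$
commutes with $V_{U^c}$, and $h_{U'}$ commutes with $V_{U'^c}$.
Proposition~\ref{prop:independence}, applied to the saturated group $V$,
gives
\[
   p\,g_Uh_{U'}\,p=p\,g_U\,p_{U^c}\,p_{U'^c}\,h_{U'}\,p=Z(g)Z(h).
\]
Since $g_U$ and $h_{U'}$ commute, so do $Z(g)$ and $Z(h)$. Since
$g_Ug_{U'}=g_{U\cup U'}$, we also get $Z(g)^2=Z(g)$.

By Lemma~\ref{lem:idempotent}, $Z(g)$ is a projection, and its range is
fixed by $g_U$ for every proper region $U$. The vector
$\eta=\prod_{g\in S}Z(g)\xi$ is therefore $C(X,L)$-fixed, and
\[
   \|\xi-\eta\|\leq\sum_{g\in S}\|\xi-Z(g)\xi\|
   \leq\sum_{g\in S}\|g_U\xi-\xi\|. \qedhere
\]
\end{proof}

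\section{Kazhdan groups of unitaries}
\label{sec:kazhdan}

Lemma~\ref{lem:labels} needs a $V$-fixed vector, and $V$ is not Kazhdan.
We get around this by implementing the action of $V$ on regions inside a
Kazhdan group.

\begin{lemma}[An exact algebra containing $\mathrm{SL}_3(\mathbb Z)$]
\label{lem:seed}
There are a separable exact unital $C^*$-algebra $C$ with a unital copy
of $\Ot$, a Kazhdan group $\Lambda\leq U(C)$, a subgroup $F\leq\Lambda$,
and a surjective homomorphism $\theta\colon F\to V$ such that
\[
        \lambda e_U\lambda^*=e_{\theta(\lambda)U}
\]
for all $\lambda\in F$ and all regions $U$.
\end{lemma}

\begin{proof}
Let $\Lambda=\mathrm{SL}_3(\mathbb Z)$. It contains free groups of every
finite rank, so some free subgroup $F$ has a surjection
$\theta\colon F\to V$. Choose a section $\tau\colon\Lambda/F\to\Lambda$
with $\tau(F)=1$. Let $\lambda\in\Lambda$ act on
$\bigotimes_{x\in\Lambda/F}\Ot$ by sending the factor at $x$ to the
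factor at $\lambda x$ through the automorphism
\[
   \operatorname{Ad}\theta\bigl(\tau(\lambda x)^{-1}\lambda\,\tau(x)\bigr).
\]
This is an action. Let $C$ be its reduced crossed product, and use the
factor at the coset $F$ as the copy of $\Ot$. The group $\Lambda$ is
exact, and reduced crossed products of exact algebras by exact groups are
exact \cite[Chapters~5 and~10]{BrownOzawa2008}.
\end{proof}

By Kirchberg's theorem, every separable exact unital $C^*$-algebra embeds
unitally into $\Ot$ \cite[Theorem~2.8]{KirchbergPhillips2000}. Hence a
unital algebra with a unital copy of $\Ot$ also has a unital copy of $C$.
In that situation we always define regions and charts using the copy of
$\Ot$ inside $C$.

Let $B_1,B_2$ be unital $C^*$-algebras with unital copies of $C$, and let
$L_j\leq U(B_j)$ be subgroups. In $B=B_1\otimes_{\max}B_2$, consider the
groups
\[
   N_1=\Bigl\{\sum_kg_k\otimes e_{U_k}:g_k\in L_1\Bigr\},
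   \qquad
   N_2=\Bigl\{\sum_ke_{U_k}\otimes g_k:g_k\in L_2\Bigr\},
\]
where $(U_k)$ ranges over the partitions of $X$ into regions. Thus
$N_j\cong C(X,L_j)$. Put
\[
        G(L_1,L_2)=\langle N_1,N_2\rangle .
\]
This group contains $L_1\otimes1$ and $1\otimes L_2$. Supports in $B$
always refer to $\Ot\otimes1$.

\begin{theorem}[Property (T)]
\label{thm:kazhdan}
Suppose that $L_1$ and $L_2$ are finitely generated and saturated, and
that each contains $\Lambda^{s_0}=\{\lambda^{s_0}:\lambda\in\Lambda\}$.
Then $G=G(L_1,L_2)$ is a saturated Kazhdan group.
\end{theorem}

\begin{proof}
The group $N_1$ contains $V\otimes1$. It is generated by the elements
\begin{equation}
\label{eq:generators}
   g\otimes e_U+1\otimes(1-e_U)
   \qquad(g\in L_1\text{ localized}),
\end{equation}
and each of them is supported wherever $g$ is. The group $N_2$ is
generated by its subgroups $C(U,L_2)$ with $U$ proper. Hence $G$ is
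saturated.

Fix a unitary representation of $G$, and let $r_j$ be the projection onto
the $N_j$-fixed vectors.

\smallskip
\noindent\emph{Step 1: the projections $r_1$ and $r_2$ commute.}
Let $\xi$ be $N_1$-fixed. The groups $N_2$ and $V\otimes1$ give a
representation of $C(X,L_2)\rtimes V$ in which $\xi$ is $V$-fixed. Let
$h$ be one of the generators \eqref{eq:generators}, supported in a proper
region $W$. By Lemma~\ref{lem:labels}, $r_2\xi$ is the projection of
$\xi$ onto the $C(W^c,L_2)$-fixed vectors. The element $h$ commutes with
$C(W^c,L_2)$ and fixes $\xi$, so it fixes $r_2\xi$. Thus $r_2$ preserves
the range of $r_1$.

\smallskip
\noindent\emph{Step 2: almost invariant vectors are close to
$N_j$-fixed vectors.}
Let $(\xi_n)$ be almost invariant, and let $a\in\{0,1\}$. The Kazhdan
group $\Lambda^{s_a}\otimes1$ lies in $G$, because $\Lambda^{s_1}$ is
conjugate to $\Lambda^{s_0}$ under $V$. So there are vectors $\xi_n'$
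fixed by this group with $\|\xi_n-\xi_n'\|\to0$.

Identify the cylinder $[a]$ with $X$ through $s_a$. By
Lemma~\ref{lem:seed}, the groups $C([a],L_2)\subseteq N_2$ and
$F^{s_a}\otimes1$ give a representation of $C(X,L_2)\rtimes_\theta F$.
The subgroup $\ker\theta$ is normal in this semidirect product. Its fixed
vectors therefore carry a representation of $C(X,L_2)\rtimes V$, in which
the vectors $\xi_n'$ are $V$-fixed. By Lemma~\ref{lem:labels}, the
distance from $\xi_n'$ to the $C([a],L_2)$-fixed vectors tends to zero.

Since $N_2=C([0],L_2)\times C([1],L_2)$, we get
$\|\xi_n-r_2\xi_n\|\to0$. Exchanging the two tensor factors gives
$\|\xi_n-r_1\xi_n\|\to0$.

\smallskip
It follows that $\|\xi_n-r_1r_2\xi_n\|\to0$. By Step~1, the vector
$r_1r_2\xi_n$ is $G$-fixed, and it is nonzero for large $n$.
\end{proof}

\section{The linear summand}
\label{sec:linear}

Throughout this section, $B$ is a unital $C^*$-algebra with a unital copy
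of $\Ot$, and $G\leq U(B)$ is a saturated Kazhdan group containing the
unitaries $H[t,t']$ and $\iota_U$. Then $i1_B=\iota_U\iota_{U^c}\in G$.

\begin{theorem}[Linear summand]
\label{thm:linear}
There is a central projection $z\in C^*(G)$ with the following
properties.
\begin{enumerate}
\item The canonical homomorphism $C^*(G)\to B$ sends $z$ to $1$.
\item The map $\rho(g)=zg$ extends to a $\Qi$-linear $*$-homomorphism
      \[
         \operatorname{span}_{\Qi}G\longrightarrow zC^*(G),
      \]
      where the span is taken inside $B$.
\end{enumerate}
\end{theorem}

Each $G_W$ is isomorphic to $G$, so it has a Kazhdan projection
$p_W\in C^*(G)$. For a clopen set $U\neq X$, possibly empty, put
\[
        c_U=p_{U^c}.
\]
One may think of $c_U$ as the event that all particles lie in $U$. The
projection $c_\varnothing$ is central and corresponds to the trivial
representation. Proposition~\ref{prop:independence} and
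Lemma~\ref{lem:local} give the following rules.
\begin{enumerate}
\item[(R1)] If $U\cup U'\neq X$, then $c_Uc_{U'}=c_{U\cap U'}$.
\item[(R2)] If $g\in G$ is supported in $U$, then $g$ commutes with
$c_U$.
\item[(R3)] If $g\in G$ is supported in $W$, where
$W\cap U=\varnothing$ and $W\cup U\neq X$, then $gc_U=c_Ug=c_U$.
\item[(R4)] Let $U,W,W'$ be disjoint with $U\cup W\cup W'\neq X$. If $g$
commutes with $c_{U\cup W}$ and $h$ commutes with $c_{U\cup W'}$, then
$c_Ughc_U=c_Ugc_Uhc_U$.
\end{enumerate}
For (R4), insert $c_{U\cup W}c_{U\cup W'}=c_U$ between $g$ and $h$. This
rule holds for elements $g,h$ of any $C^*$-algebra containing $C^*(G)$.
We compute in a faithful representation of $C^*(G)$.

\subsection{The one-particle eigenvalue}

For a proper region $U$, choose an admissible pair $(t,t')$ with $t$ a
chart onto $U$, and define the self-adjoint element
\[
        T_U=c_U\,H[t,t']\,c_U\in C^*(G).
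\]
It does not depend on the choices. Indeed, two choices of $t'$ differ by
an element of $V_{U^c}$, and $H[tv,t'v]=H[t,t']$ for $v\in V$. It follows
that $vT_Uv^{-1}=T_{vU}$.

Let $U'$ be the region of $t'$, and let $\sigma\in V$ be the
transposition that exchanges $t$ and $t'$. A matrix multiplication gives
\begin{equation}
\label{eq:hadamard}
        \sigma H[t,t']=H[t,t']\,\iota_{U'}^2 .
\end{equation}

Every $g\in G$ supported in $U$ commutes with $T_U$. To see this, put
$g'=\sigma g\sigma$. Then $gg'$ commutes with $H[t,t']$, while $g$
commutes with $c_U$ by (R2) and $g'c_U=c_Ug'=c_U$ by (R3).

\begin{lemma}[Escape estimate]
\label{lem:escape}
Let $(t,t')$ be an admissible pair with regions $U,U'$. Let $W\supseteq U$
be a region disjoint from $U'$ with $W\cup U'\neq X$. Then
\[
   \bigl\|c_W\,H[t,t']\,(c_W-c_{W\setminus U})\bigr\|\leq1/\sqrt2 .
\]
\end{lemma}

\begin{proof}
Let $\xi$ lie in the range of $c_W-c_{W\setminus U}$, and put
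$\eta=H[t,t']\xi$. By \eqref{eq:hadamard} and (R3), $\sigma\eta=\eta$.
Hence $\|c_W\eta\|=\|c_{\sigma W}\eta\|$. By (R1), the projections $c_W$
and $c_{\sigma W}$ commute and have product $c_{W\setminus U}$. By (R3),
$c_{W\setminus U}\eta=c_{W\setminus U}\xi=0$. Therefore
$2\|c_W\eta\|^2\leq\|\eta\|^2=\|\xi\|^2$.
\end{proof}

\begin{lemma}[Spectral gap]
\label{lem:gap}
The spectrum of $T_U$ is contained in
$[-\tfrac12,\tfrac12]\cup\{\pm\tfrac1{\sqrt2},1\}$.
\end{lemma}

\begin{proof}
Write $T=T_U$. On the range of $c_\varnothing$ we have $T=1$. On the
range of $c_U-c_\varnothing$ we have $T^2\leq\frac12$, by
Lemma~\ref{lem:escape} with $W=U$. It therefore suffices to prove that
\begin{equation}
\label{eq:polynomial}
   (1-2T^2)(1-4T^2)=1-6T^2+8T^4\geq0
\end{equation}
on the range of $c_U$.

Choose an admissible tuple $(t_1,t_2,t_3,t_4)$ with regions
$U_1=U,U_2,U_3,U_4$. Write $H_{kl}=H[t_k,t_l]$, and write $c_I$ for the
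projection attached to $\bigcup_{k\in I}U_k$. By (R1),
$c_Ic_J=c_{I\cap J}$. Let $\xi=c_U\xi$, and put
\[
        R=H_{12}H_{34}H_{13},\qquad \eta=R\xi .
\]
The first column of the scalar matrix $R$ is constant. If $\pi\in V$
permutes the four charts, then $R^{-1}\pi R$ is therefore supported in
$U_2\cup U_3\cup U_4$, and it fixes $\xi$ by (R3). So $\pi\eta=\eta$,
and $\|c_I\eta\|$ depends only on $|I|$.

By (R2), $H_{13}\xi=c_{\{1,3\}}H_{13}\xi$. Using (R1)--(R3), we obtain
\[
   c_{\{1,2\}}\eta=H_{12}\,c_{\{1,2\}}H_{13}\xi=H_{12}T\xi,
   \qquad
   c_{\{1\}}\eta=c_{\{1\}}H_{12}T\xi=T^2\xi .
\]

Consider the four commuting projections $c_I$ with $|I|=3$. The $c_I$
with $|I|=2$ are their products in pairs, and those with $|I|=1$ are
their products in triples. On a joint eigenspace where exactly $m$ of the
four equal one, the operator
\[
        1-\sum_{|I|=2}c_I+2\sum_{|I|=1}c_I
\]
equals $1-\binom m2+2\binom m3$. For $m=0,\ldots,4$ these values are
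$1,1,0,0,3$, so the operator is positive. Evaluating it at $\eta$ gives
\[
        \|\xi\|^2-6\|T\xi\|^2+8\|T^2\xi\|^2\geq0,
\]
which is \eqref{eq:polynomial}.
\end{proof}

By Lemma~\ref{lem:gap}, the spectral projection $y_U$ of $T_U$ at
$1/\sqrt2$ belongs to $C^*(G)$. It commutes with the unitary $\iota_U$,
which has order four. Define
\[
        z_U=y_U\,\mathbf 1_{\{i\}}(\iota_U)\leq c_U-c_\varnothing .
\]
Then $vz_Uv^{-1}=z_{vU}$ for $v\in V$, and $z_U$ commutes with every
element of $G$ supported in $U$.

\begin{lemma}[Additivity]
\label{lem:additive}
If $U,U'$ are disjoint regions with proper union $W$, then
$z_Uz_{U'}=0$ and $z_W=z_U+z_{U'}$.
\end{lemma}

\begin{proof}
The first assertion follows from $c_Uc_{U'}=c_\varnothing$. Choose an
admissible tuple $(t,t',u,u')$ in which $t,t'$ are charts onto $U,U'$.
Put
\[
        P=c_WH[t,u]c_W,\qquad P'=c_WH[t',u']c_W .
\]
The product $H[t,u]H[t',u']$ is the Hadamard unitary of the pair
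$(ts_0^*+t's_1^*,\,us_0^*+u's_1^*)$, whose first member is a chart onto
$W$. Thus $T_W=PP'$ by (R4). Rules (R1)--(R3) give
\[
   Pc_U=T_U,\qquad Pc_{U'}=c_{U'},\qquad
   P'c_U=c_U,\qquad P'c_{U'}=T_{U'} .
\]
All these elements are self-adjoint, so $P$ and $P'$ commute with $c_U$
and $c_{U'}$.

The projection $c_W$ is the orthogonal sum of $c_\varnothing$,
$c_U-c_\varnothing$, $c_{U'}-c_\varnothing$ and
\[
        d=(c_W-c_U)(c_W-c_{U'}).
\]
On the first three pieces, $T_W$ acts as $1$, $T_U$ and $T_{U'}$,
respectively. By Lemma~\ref{lem:escape}, $\|Pd\|$ and $\|P'd\|$ are at
most $1/\sqrt2$. Hence $\|T_Wd\|\leq\frac12$, and $y_W=y_U+y_{U'}$.
Finally, by (R3), $\iota_W=\iota_U\iota_{U'}$ acts as $\iota_U$ on the
range of $y_U$ and as $\iota_{U'}$ on the range of $y_{U'}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear}}

\noindent\emph{Step 1: the central projection.}
Put $z=\sum_kz_{U_k}$, where $(U_k)$ is a partition of $X$ into proper
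regions. By Lemma~\ref{lem:additive}, the sum is unchanged under
refinement, so it does not depend on the partition. A partition with at
least three members shows that $z$ is a projection. Note that
$zc_\varnothing=0$.

Let $g\in G$ be supported in a proper region $U$. Split $U^c$ into two
regions and apply (R3) to each. This gives
\begin{equation}
\label{eq:support}
        gz_{U^c}=z_{U^c}g=z_{U^c}.
\end{equation}
Since $g$ also commutes with $z_U$, it commutes with $z=z_U+z_{U^c}$.
Localized elements generate $G$, so $z$ is central.

Represent $B$ faithfully and unitally on a Hilbert space. Since
$\iota_{U^c}\in G_{U^c}$, the vectors fixed by $G_{U^c}$ form exactly the
range of $e_U$. So the canonical homomorphism sends $c_U$ to $e_U$, $T_U$
to $e_U/\sqrt2$, and $z_U$ to $e_U$. This proves (1).

\smallskip
\noindent\emph{Step 2: a copy of $\Ot$.}
Put $D=zC^*(G)$, and write $1$ for its unit. For nonempty words
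$\mu,\nu$, choose $v\in V$ with $vs_\nu=s_\mu$, and put
\[
        S_{\mu,\nu}=\rho(v)z_{[\nu]} .
\]
By \eqref{eq:support}, this does not depend on $v$. Consequently
\[
   S_{\mu,\nu}^*=S_{\nu,\mu},\qquad
   S_{\mu,\nu}S_{\nu,\kappa}=S_{\mu,\kappa},\qquad
   S_{\mu,\mu}=z_{[\mu]},\qquad
   S_{\mu,\nu}=S_{\mu0,\nu0}+S_{\mu1,\nu1}.
\]
It follows that $S_a=S_{a0,0}+S_{a1,1}$, for $a=0,1$, are Cuntz
isometries with $S_aS_b^*=S_{a,b}$ and $S_aS_{\mu,\nu}=S_{a\mu,\nu}$. Let
$\chi\colon\Ot\to D$ be the unital homomorphism they define. By induction
on the lengths of the words, $\chi(s_\mu s_\nu^*)=S_{\mu,\nu}$. Hence
\[
   \chi(e_U)=z_U,\qquad \chi(v)=\rho(v)\quad(v\in V),\qquad
   \chi(\iota_U)=\rho(\iota_U).
\]
The last identity uses the definition of $z_U$ and \eqref{eq:support}. In
particular $\rho(i1_B)=i$.

For every chart $t$ and every $g\in G$, we have
\begin{equation}
\label{eq:rho-chart}
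   \rho(g^t)=\chi(t)\rho(g)\chi(t)^*+1-\chi(tt^*).
\end{equation}
Indeed, both sides are multiplicative in $g$. For localized $g$, the
identity follows from (V2), \eqref{eq:transport} and \eqref{eq:support}.

Next we show that $\rho(H[t,t'])=\chi(H[t,t'])$. By \eqref{eq:support},
the left side is the identity outside the ranges of $\chi(t)$ and
$\chi(t')$. With respect to these two isometries it is a self-adjoint
matrix
\[
   \begin{pmatrix}\alpha&\beta\\ \beta^*&\delta\end{pmatrix}\in M_2(D).
\]
Since $z_U\leq y_U$, we have $\alpha=1/\sqrt2$. Applying $\rho$ to
\eqref{eq:hadamard} gives $\beta^*=\alpha$ and $\delta=-\beta$. So the
matrix is $H$.

\smallskip
\noindent\emph{Step 3: linear relations.}
Since $\rho(i1_B)=i$, clearing denominators reduces (2) to the following
claim: if $g_1+\cdots+g_n=0$ in $B$, with $g_k\in G$, then
$\rho(g_1)+\cdots+\rho(g_n)=0$. After doubling the relation and adding
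pairs $(1,-1)$, we may assume that $n$ is a power of two and that at
least one such pair occurs. Then
\[
        x=\frac1n\sum_k\rho(g_k)
\]
has norm less than one.

Choose an admissible tuple $(t_1,\ldots,t_n)$, and let $U$ be the region
of $t_1$. There is a product $R$ of unitaries $H[t_k,t_l]$ with
$Rt_1=n^{-1/2}\sum_kt_k$. Put
\[
        g=R^{-1}g_1^{t_1}\cdots g_n^{t_n}R\in G.
\]
Then $t_1^*gt_1=n^{-1}\sum_kg_k=0$. By Step~2, the same computation in
$D$ gives $\chi(t_1)^*\rho(g)\chi(t_1)=x$.

The projections $e_U$ and $ge_Ug^{-1}$ are orthogonal. So the group
elements $\iota_U^2=1-2e_U$ and $g\iota_U^2g^{-1}$ commute. Applying
$\rho$, we see that $z_U$ and $\rho(g)z_U\rho(g)^*$ commute. Hence
$z_U\rho(g)z_U$ is a partial isometry. Its norm is $\|x\|<1$, so $x=0$.
\qed

\section{Finitely generated groups that determine the norm}
\label{sec:norm}

\begin{proposition}[Automatic continuity]
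\label{prop:norm}
Let $B$ be a separable unital $C^*$-algebra with a unital copy of $\Ot$.
Every finite set of localized unitaries is contained in a finitely
generated saturated group $L\leq U(B)$ such that:
\begin{enumerate}
\item the algebra $\mathcal R=\operatorname{span}_{\Qi}L$ is dense in $B$
      and contains every $e_U$;
\item every unital $\Qi$-linear $*$-homomorphism from $\mathcal R$ to a
      $C^*$-algebra extends to a $*$-homomorphism on $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L_0$ be generated by the given set, $V$ and $\iota_{[0]}$. Its
$\Qi$-span contains every $e_U$, and hence $s_0$ and $s_1$, by (V2).

Put $t_k=s_1^ks_0$ for $k\geq1$. These isometries have orthogonal ranges
below $e_{[1]}$. Choose points $\alpha_k+i\beta_k\in\Qi$ on the unit
circle that tend to $1$ and have $\beta_k\neq0$. Put
\[
        c=1+\sum_k(\alpha_k-1)t_kt_k^*\in B.
\]
Choose a countable dense $\Qi$-$*$-subalgebra $\mathcal R_0\subseteq B$
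that contains $L_0$ and $c$ and is closed under square roots of positive
elements. List its self-adjoint unitaries as $u_1,u_2,\ldots$, and put
\[
   w=1+\sum_kt_k(\alpha_k-1+i\beta_ku_k)t_k^* .
\]
The series converges in norm. The element $w$ is a unitary supported in
$[1]$, and $w+w^*=2c$. Let $L=\langle L_0,w\rangle$.

Since $t_k^*wt_k=\alpha_k+i\beta_ku_k$, every $u_k$ lies in $\mathcal R$.
If $x\in\mathcal R_0$ is a self-adjoint contraction and
$y=(1-x^2)^{1/2}$, then
\[
        s_0xs_0^*+s_0ys_1^*+s_1ys_0^*-s_1xs_1^*
\]
is some $u_k$, and $x=s_0^*u_ks_0$. Thus
$\mathcal R_0\subseteq\mathcal R$, which proves (1).

Let $\varphi$ be a homomorphism as in (2). If $x\in\mathcal R_0$ and
$q>\|x\|^2$ is rational, then $q-x^*x$ is the square of a self-adjoint
element of $\mathcal R_0$. Hence $\varphi$ is contractive on
$\mathcal R_0$, and this restriction extends to a $*$-homomorphism $\psi$
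on $B$.

It remains to show that $\varphi(w)=\psi(w)$. Put
$f_n=\sum_{k\leq n}t_kt_k^*$ and $x_n=(w-1)(1-f_n)\in\mathcal R$. Then
$w-x_n\in\mathcal R_0$, and
\[
        x_n^*x_n=(2-2c)(1-f_n)
\]
is an element of $\mathcal R_0$ whose norm tends to zero. So both
$\varphi(x_n)$ and $\psi(x_n)$ tend to zero, and
$\varphi(w)-\psi(w)=\varphi(x_n)-\psi(x_n)$ vanishes.
\end{proof}

\begin{theorem}[Tensor products as summands]
\label{thm:tensor}
Let $B_1,B_2$ be separable unital $C^*$-algebras with unital copies of
$C$, and put $B=B_1\otimes_{\max}B_2$. Given finitely many localized
unitaries in each $B_j$, there are groups $L_j\leq U(B_j)$ containing
them with the following properties. The group $G=G(L_1,L_2)$ satisfies
the hypotheses of Theorem~\ref{thm:linear}, it spans a dense subspace of
$B$, and there is an isomorphism
\[
   \psi\colon B\longrightarrow zC^*(G)
   \qquad\text{with}\qquad
   \psi(g)=zg\quad(g\in G).
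\]
\end{theorem}

\begin{proof}
Add to the given unitaries a finite generating set of $\Lambda^{s_0}$,
one unitary $H[t,t']$, and $\iota_{[0]}$. Let $L_j$ and $\mathcal R_j$ be
given by Proposition~\ref{prop:norm}. By Theorem~\ref{thm:kazhdan}, $G$
satisfies the hypotheses of Theorem~\ref{thm:linear}.

The $\Qi$-span of $G$ is the algebra generated by $\mathcal R_1\otimes1$
and $1\otimes\mathcal R_2$. In particular it is dense in $B$. By
Theorem~\ref{thm:linear}(2), $\rho$ gives commuting homomorphisms on
$\mathcal R_1$ and $\mathcal R_2$. By Proposition~\ref{prop:norm}, they
extend to $B_1$ and $B_2$. The resulting homomorphism
$\psi\colon B\to zC^*(G)$ agrees with $\rho$ on $G$, so it is surjective.
By Theorem~\ref{thm:linear}(1), the canonical homomorphism $C^*(G)\to B$
is a left inverse of $\psi$.
\end{proof}

Note that $\psi(e_U)=z_U$, because $\rho(\iota_U)=iz_U+z-z_U$.

\section{Changing the unit}
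\label{sec:unit}

The algebras in Theorem~\ref{thm:tensor} contain $\Ot$ unitally, so their
units vanish in $K_0$. We now enlarge the unit by a projection. On the
group side this amounts to adjoining one finite group.

\begin{theorem}[Enlarged corners]
\label{thm:unit}
Let $B_1,B_2$ and $B$ be as in Theorem~\ref{thm:tensor}. Let $f_j\in B_j$
be projections with $f=f_1\otimes f_2\neq0$. Then
\[
        A=(1\oplus f)\,M_2(B)\,(1\oplus f)
\]
is isomorphic to a direct summand of the full $C^*$-algebra of a Kazhdan
group.
\end{theorem}

\begin{proof}
Regard $B$ as the upper left corner of $A$. Let $x_0\in A$ be the
canonical partial isometry with $x_0^*x_0=f$ and $x_0x_0^*=1_A-1_B$.

\smallskip
\noindent\emph{Step 1: the group.}
Choose admissible tuples $(t_1,\ldots,t_6)$ in $B_1$ and $(u_1,u_2)$ in
$B_2$. Let $U_k$ be the region of $t_k$, and put
$U_*=U_1\cup\cdots\cup U_6$. For $2\leq k\leq6$, let $a_k\in B_1$ be the
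self-adjoint unitary that exchanges the partial isometries $t_1f_1$ and
$t_kf_1$ and is the identity off their ranges. Let $b\in B_2$ exchange
$u_1f_2$ and $u_2f_2$ in the same way. These unitaries are localized.
Apply Theorem~\ref{thm:tensor} to them, obtaining $G$, $z$ and $\psi$.

The group $G$ contains
\[
   a_k\otimes u_1u_1^*+1\otimes(1-u_1u_1^*)
   \qquad\text{and}\qquad
   t_1t_1^*\otimes b+(1-t_1t_1^*)\otimes1 .
\]
In the coordinates $t_k\otimes u_l$, the first is the transposition of
$(1,1)$ and $(k,1)$, acting over the projection $f_1\otimes1$. The second
is the transposition of $(1,1)$ and $(1,2)$, acting over $1\otimes f_2$.
Their commutator is a $3$-cycle on these three indices, acting over $f$.
These $3$-cycles generate the alternating group on the seven indices
involved. In particular, $G$ contains the even permutations of the
partial isometries
\[
        x_k=t_kf_1\otimes u_1f_2\qquad(1\leq k\leq6).
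\]

Let $K$ be the alternating group on $\{0,\ldots,6\}$, embedded in $U(A)$
by
\[
   \gamma\longmapsto\sum_{k=0}^6x_{\gamma(k)}x_k^*+1_A-\sum_{k=0}^6x_kx_k^* .
\]
Write $K_k$ for the stabilizer of $k$. Embed $G$ in $U(A)$ by
$g\mapsto g\oplus f$. Then $K_0\subseteq G$, and its elements are
supported in $U_*$. Put
\[
        \Gamma=\langle G,K\rangle .
\]
The $3$-cycle $\gamma_{kl}=(0\,k\,l)$ commutes with every element of $G$
supported outside $U_k\cup U_l$.

\smallskip
\noindent\emph{Step 2: an idempotent, and property \textup{(T)}.}
Let $U$ be a clopen set disjoint from $U_*$ with $U\cup U_*\neq X$. By
(R3), $K_0$ fixes the range of $c_U$. The set $K\setminus K_0$ is a
single double coset of $K_0$. Hence
\[
        Q_U=c_U\gamma c_U\in C^*(\Gamma)
\]
is the same for all $\gamma\in K\setminus K_0$. The product
$\gamma_{12}\gamma_{34}$ moves $0$, so (R4) gives
\[
   Q_U=c_U\gamma_{12}\gamma_{34}c_U=Q_U^2 .
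\]
By Lemma~\ref{lem:idempotent}, $Q_U$ is the projection onto the vectors
fixed by both $G_{U^c}$ and $K$.

Take $U=\varnothing$. An almost invariant sequence for $\Gamma$ is
asymptotic to a sequence of $G$-fixed vectors. By the estimate in
Lemma~\ref{lem:idempotent}, it is asymptotic to a sequence in the range
of $Q_\varnothing$. So $\Gamma$ is Kazhdan.

\smallskip
\noindent\emph{Step 3: cutting down the linear summand.}
Now let $U$ be nonempty. Choose $(t,t')$ with $t$ a chart onto $U$ so
that $(t,t',t_1,\ldots,t_6)$ is admissible. The projection $Q_U$ commutes
with $G_U$. It also commutes with $T_U$, because (R4) gives
\[
   T_UQ_U=c_UH[t,t']\gamma_{12}c_U=c_U\gamma_{12}H[t,t']c_U=Q_UT_U .
\]
Thus $n=Q_Uz_U$ is a projection. It commutes with the elements
$z_Ug^t=\psi(tgt^*)$ for $g\in G$, and hence with $\psi(e_UBe_U)$.
Consequently
\[
        z'=\psi(t)^*n\,\psi(t)
\]
is a projection below $z$ that commutes with $\psi(B)$, and therefore
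with $G$. Define a homomorphism $\psi'\colon B\to C^*(\Gamma)$ by
$\psi'(x)=z'\psi(x)$. Then
\[
   \psi'(e_U)=n,\qquad g\psi'(x)=\psi'(gx)\quad(g\in G,\ x\in B).
\]

We claim that
\begin{equation}
\label{eq:spectator}
   \gamma_{kl}\,\psi'(e_W)=\psi'(e_W)
   \quad\text{whenever }W\cap(U_k\cup U_l)=\varnothing .
\end{equation}
By splitting $W$, assume that $W\cup U_k\cup U_l\neq X$. There is
$v\in V$ supported outside $U_k\cup U_l$ with $vW=U$. Then
$\psi'(e_W)=v^{-1}nv$. The element $\gamma_{kl}$ commutes with $v$ and
satisfies $\gamma_{kl}n=n$, which proves the claim.

\smallskip
\noindent\emph{Step 4: the homomorphism on $A$.}
Say that a group element $\gamma$ fixes $y\in C^*(\Gamma)$ if
$\gamma y=y$. By \eqref{eq:spectator}, $K$ fixes $\psi'(1-e_{U_*})$, and
$K_k$ fixes $\psi'(e_{U_k})$ for $k\geq1$. The element
$\psi'(e_{U_k}-x_kx_k^*)$ is also fixed by $K_0\subseteq G$, and $K_0$
and $K_k$ generate $K$. Therefore $K$ fixes
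\[
        r=\psi'\Bigl(1_B-\sum_{k=1}^6x_kx_k^*\Bigr).
\]

Put $w_k=\psi'(x_k)$ for $k\geq1$. Then $K_k$ fixes $w_k$, and
$\gamma w_k=w_{\gamma(k)}$ for $\gamma\in K_0$. So there is a unique
element $w_0$ such that
\[
   \gamma w_k=w_{\gamma(k)}\qquad(\gamma\in K,\ 0\leq k\leq6).
\]
It satisfies $w_0^*w_0=\psi'(f)$. Since $w_0=\gamma_{kl}^{-1}w_k$, it is
fixed by $G_{(U_k\cup U_l)^c}$. Taking $(k,l)=(1,2)$ and $(3,4)$ and
using Lemma~\ref{lem:local}(3), we see that $G$ fixes $w_0$. Hence
$c_\varnothing w_0=w_0$, and so $z'w_0=0$.

Thus $w_0$ is a partial isometry with initial projection $\psi'(f)$ and
range orthogonal to $\psi'(1_B)$. It follows that $\psi'$ extends to a
$*$-homomorphism
\[
   \Psi\colon A\longrightarrow C^*(\Gamma)
   \qquad\text{with}\qquad \Psi(x_0)=w_0 .
\]
Put
\[
        z''=\Psi(1_A)=z'+w_0w_0^*=r+\sum_{k=0}^6w_kw_k^* .
\]
The first expression shows that $gz''=\Psi(g)$ for $g\in G$, and the
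second shows the same for $g\in K$. So it holds for all $g\in\Gamma$.
Taking adjoints gives $z''g=\Psi(g)$ as well. Hence $z''$ is central and
$\Psi(A)=z''C^*(\Gamma)$.

Finally, consider the canonical homomorphism $C^*(\Gamma)\to A$. On $G$
it is the sum of the inclusion into $B$ and a trivial representation, so
it sends $\psi(x)$ to $x$ for $x\in B$. It sends $Q_U$ to a projection
above $e_U$. Hence it sends $n$ to $e_U$, $z'$ to $1_B$, and $w_0$ to
$x_0$. It is therefore a left inverse of $\Psi$, and $\Psi$ is injective.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $A\neq0$. We use Cuntz's results that, in a purely
infinite simple algebra, every $K_0$-class is represented below each
nonzero projection, and nonzero projections with the same class are
equivalent \cite{Cuntz1981}.

Let $q\in\Oi$ be a nonzero projection with $[q]=0$, and let $f_0\leq q$
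be equivalent to $1$. Put
\[
   B_1=q\Oi q,\qquad B_2=q\Oi q\otimes A,\qquad
   f_1=f_0,\qquad f_2=f_0\otimes1_A .
\]
Since $q$ is equivalent to $q\oplus q$, each $B_j$ contains $\Ot$
unitally, and hence contains $C$ unitally. The algebra $B_1$ is nuclear.
So $B=B_1\otimes_{\max}B_2$ is the corner of
\[
        \Oi\otimes\Oi\otimes A\cong A
\]
defined by $q\otimes q\otimes1$. In the purely infinite simple algebra
$\Oi\otimes\Oi$, the nonzero projections $1-q\otimes q$ and
$f_0\otimes f_0$ both have class $[1]$. They are therefore equivalent.
With $f=f_1\otimes f_2$, this gives
\[
        A\cong(1\oplus f)\,M_2(B)\,(1\oplus f).
\]
By Theorem~\ref{thm:unit}, $A$ is a direct summand of $C^*(\Gamma_0)$ for
some Kazhdan group $\Gamma_0$.

By Ollivier and Wise \cite[Theorem~1.1]{OllivierWise2007}, every
countable group $\Gamma_0$ fits into an exact sequence
\[
        1\longrightarrow N\longrightarrow\Gamma
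        \longrightarrow\Gamma_0\longrightarrow1
\]
with $\Gamma$ torsion-free and $N$ Kazhdan. In our case $\Gamma$ is an
extension of Kazhdan groups, so it is Kazhdan and finitely generated. The
Kazhdan projection of $N$ is central in $C^*(\Gamma)$, and the summand it
defines is $C^*(\Gamma_0)$. Hence $A$ is a direct summand of
$C^*(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) A Kirchberg algebra is $\Oi$-stable
\cite[Theorem~3.15]{KirchbergPhillips2000}, so Theorem~\ref{thm:main}
applies to it.

Conversely, let $A$ be an algebra as in (1) that is a summand of
$C^*(\Gamma)$, with $\Gamma$ Kazhdan. Suppose that $A$ has a tracial
state. Its GNS von Neumann algebra is injective, so the corresponding
representation of $\Gamma$ is amenable. An amenable representation of a
Kazhdan group has a nonzero finite-dimensional subrepresentation
\cite{BekkaValette1993}. This is impossible, because $A$ is simple and
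infinite-dimensional. So $A$ has no tracial state. A unital simple exact
$\mathcal Z$-stable algebra without tracial states is purely infinite
\cite{Rordam2004}.

(2) Let $A\neq0$ be separable. Represent $\Ot$ unitally on $\ell^2$, and
let
\[
   E=A\otimes\mathcal K(\ell^2)+1\otimes\Ot
   \subseteq\mathcal M\bigl(A\otimes\mathcal K(\ell^2)\bigr).
\]
This is a separable unital split extension of $\Ot$ by
$A\otimes\mathcal K(\ell^2)$. Since $\Ot$ is $KK$-equivalent to $0$ and
$\Oi$ is $KK$-equivalent to $\mathbb C$, the algebra $E\otimes\Oi$ is
$KK$-equivalent to $A$. Apply Theorem~\ref{thm:main} to $E\otimes\Oi$.
The last assertion follows because every $\mathbb Z/2$-graded countable
abelian group is the $K$-theory of a separable $C^*$-algebra.

(3) Since $\Oi$ is simple and nuclear,
$\Prim(A\otimes\Oi)\cong\Prim A$. Apply Theorem~\ref{thm:main} to
$A\otimes\Oi$.
\end{proof}

\begin{remark}[Some hypothesis is needed]
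\label{rem:interval}
For any discrete group $\Gamma$, the characters of $C^*(\Gamma)$ form a
compact group, and the characters of a direct summand form an open subset
of it. Any two points of such a subset have homeomorphic pointed
neighbourhoods. Hence $C[0,1]$ is not a direct summand of $C^*(\Gamma)$,
although $C[0,1]\otimes\Oi$ is one for a suitable $\Gamma$. We do not know
whether Theorem~\ref{thm:main} extends to all separable unital properly
infinite $C^*$-algebras.
\end{remark}

\begin{thebibliography}{BGP26b}

\bibitem[AW81]{AkemannWalter1981}
C.~A. Akemann and M.~E. Walter, \emph{Unbounded negative definite
functions}, Canad. J. Math. \textbf{33} (1981), 862--871.

\bibitem[BL17]{BarlakLi2017}
S.~Barlak and X.~Li, \emph{Cartan subalgebras and the UCT problem}, Adv.
Math. \textbf{316} (2017), 748--769.

\bibitem[BHV08]{BHV2008}
B.~Bekka, P.~de~la Harpe, and A.~Valette, \emph{Kazhdan's property (T)},
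Cambridge University Press, 2008.

\bibitem[BV93]{BekkaValette1993}
M.~E.~B. Bekka and A.~Valette, \emph{Kazhdan's property (T) and amenable
representations}, Math. Z. \textbf{212} (1993), 293--299.

\bibitem[Bri04]{Brin2004}
M.~G. Brin, \emph{Higher dimensional Thompson groups}, Geom. Dedicata
\textbf{108} (2004), 163--192.

\bibitem[BO08]{BrownOzawa2008}
N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional
approximations}, American Mathematical Society, 2008.

\bibitem[BGP26a]{BGP2026a}
A.~Buss, L.~F. Garcia, and T.~Pacheco, \emph{$B(H)$ is not a twisted
groupoid $C^*$-algebra}, arXiv:2603.21946.

\bibitem[BGP26b]{BGP2026b}
A.~Buss, L.~F. Garcia, and T.~Pacheco, \emph{Von Neumann algebras as
reduced twisted groupoid $C^*$-algebras}, arXiv:2609.10835.

\bibitem[BS21]{BussSims2021}
A.~Buss and A.~Sims, \emph{Opposite algebras of groupoid $C^*$-algebras},
Israel J. Math. \textbf{244} (2021), 759--774.

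\bibitem[CFP96]{CFP1996}
J.~W. Cannon, W.~J. Floyd, and W.~R. Parry, \emph{Introductory notes on
Richard Thompson's groups}, Enseign. Math. (2) \textbf{42} (1996),
215--256.

\bibitem[Cun81]{Cuntz1981}
J.~Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. (2)
\textbf{113} (1981), 181--197.

\bibitem[ES26]{EvingtonSibbel2026}
S.~Evington and P.~Sibbel, \emph{Every classifiable simple $C^*$-algebra
has a $C^*$-diagonal}, arXiv:2611.04648.

\bibitem[KP00]{KirchbergPhillips2000}
E.~Kirchberg and N.~C. Phillips, \emph{Embedding of exact $C^*$-algebras
in the Cuntz algebra $\mathcal O_2$}, J. Reine Angew. Math. \textbf{525}
(2000), 17--53.

\bibitem[Li20]{Li2020}
X.~Li, \emph{Every classifiable simple $C^*$-algebra has a Cartan
subalgebra}, Invent. Math. \textbf{219} (2020), 653--699.

\bibitem[Mor26]{Moradi2026}
M.~Moradi, \emph{A quasidiagonal $C^*$-algebra with a nonquasidiagonal
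maximal tensor square}, arXiv:2610.00230.

\bibitem[Nis26]{Nishikawa2026}
H.~Nishikawa, \emph{Embeddings of matrix algebras into the universal Roe
algebra}, arXiv:2610.05410.

\bibitem[OW07]{OllivierWise2007}
Y.~Ollivier and D.~T. Wise, \emph{Kazhdan groups with infinite outer
automorphism group}, Trans. Amer. Math. Soc. \textbf{359} (2007),
1959--1976.

\bibitem[OZ76]{OlsenZame1976}
C.~L. Olsen and W.~R. Zame, \emph{Some $C^*$-algebras with a single
generator}, Trans. Amer. Math. Soc. \textbf{215} (1976), 205--217.

\bibitem[Ols90]{Olshanski1990}
G.~I. Olshanski, \emph{Unitary representations of infinite-dimensional
pairs $(G,K)$ and the formalism of R.~Howe}, in Representation of Lie
groups and related topics, Gordon and Breach, 1990, 269--463.

\bibitem[Ope26]{OpenAI2026}
OpenAI, \emph{An explicit obstruction to nuclear norm-ultrapower
embeddings}, preprint, 2026, \texttt{github.com/openai/math}.

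\bibitem[Ren80]{Renault1980}
J.~Renault, \emph{A groupoid approach to $C^*$-algebras}, Lecture Notes
in Mathematics, vol.~793, Springer, 1980.

\bibitem[R{\o}r04]{Rordam2004}
M.~R{\o}rdam, \emph{The stable and the real rank of
$\mathcal Z$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15}
(2004), 1065--1084.

\bibitem[Val84]{Valette1984}
A.~Valette, \emph{Minimal projections, integrable representations and
property (T)}, Arch. Math. (Basel) \textbf{43} (1984), 397--406.

\bibitem[Wan75]{Wang1975}
P.~S. Wang, \emph{On isolated points in the dual spaces of locally
compact groups}, Math. Ann. \textbf{218} (1975), 19--34.

\end{thebibliography}

\end{document}
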